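\documentclass[12pt,a4paper,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\allowdisplaybreaks

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
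\numberwithin{equation}{section}

\begin{document}

\title[Cusp Forms of Singular Weight and Sup-Norms]{Cusp Forms of Singular Weight and Eigenfunctions of Small Sup-Norm on Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We show that in every odd dimension $n \geq 3$ there are closed hyperbolic manifolds with an infinite sequence of $L^2$-normalized Laplace eigenfunctions of sup-norm $O(\lambda^{1/4})$, whereas the general bound is $O(\lambda^{(n-1)/4})$. Such a sequence exists on a finite cover of every arithmetic manifold of the second type. The eigenfunctions are Fourier coefficients of a cusp form of singular weight for $O(2, n+1)$, which we construct as the theta lift of a constant function.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a closed hyperbolic manifold of dimension $n$ and let $\psi$ be an eigenfunction of the positive Laplace operator $\Delta$ with eigenvalue $\lambda \geq 2$ and $\lVert \psi \rVert_2 = 1$. By \cite{Hormander} we have
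\begin{align}\label{eq:LocalBound}
\lVert \psi \rVert_\infty \ll \lambda^{\frac{n-1}{4}}.
\end{align}
This estimate holds on every closed manifold and is attained on the sphere. In negative curvature it can be improved by a factor $\sqrt{\log \lambda}$, see \cite{Berard}, but most eigenfunctions are expected to be of size $O(\lambda^\varepsilon)$.

The sup-norm problem asks to lower the exponent in \eqref{eq:LocalBound}. For Hecke--Maass forms on arithmetic surfaces \cite{IwaniecSarnak} obtained $\frac{5}{24} + \varepsilon$, and for cusp forms on certain Bianchi manifolds \cite{BHM} obtained $\frac{5}{12} + \varepsilon$. The power saving of \cite{Marshall} for quasi-split real groups covers hyperbolic space only for $n \leq 3$. For $n \geq 4$ we know of no closed hyperbolic manifold in the literature on which the exponent has been lowered for even one infinite sequence of eigenfunctions. The results on theta lifts point in the opposite direction. On arithmetic manifolds defined by quadratic forms they produce large eigenfunctions, see \cite{RudnickSarnak}, \cite{Donnelly}, \cite{BrumleyMarshall}. For odd $n$ the last of these papers reaches $\lambda^{(n-2)/4}$ up to a power of $\log \lambda$.

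The purpose of this paper is to construct eigenfunctions whose exponent does not grow with the dimension. We will obtain the exponent $\frac{1}{4}$ for all odd $n$. This is the smallest positive value allowed by the purity conjecture of \cite{Sarnak}.

Let us describe the construction. For $n \geq 4$, $n \neq 7$, an arithmetic hyperbolic manifold comes either from a quadratic form or from a skew-hermitian space $V_1$ over a quaternion division algebra $D$, see \cite{VinbergShvartsman}, \cite{LiMillson}. The latter manifolds are said to be of the second type. They are closed and exist in all odd dimensions $n \geq 3$. To keep the notation light, we take the centre of $D$ to be $\IQ$ until the end of the introduction. Adding a line to $V_1$ yields an isotropic skew-hermitian space $V$ whose isometry group has real points $O(2, l)$, where $l = n + 1$. The singular weight for this group is
$$\kappa = \frac{l}{2} - 1 = \frac{n-1}{2}.$$
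The space $V$ carries theta functions $\Theta(h, Z)$. They have weight $\kappa$ in the variable $Z$ on the hermitian domain of $O(2, l)$, and in $h \in \SL_2(\IR)$ they are invariant under a cocompact group $\Gamma_D(N)$ of units of $D$. Although the quotient in the variable $Z$ is not compact, we have

\begin{prop}[{see Proposition \ref{prop:ThetaBounded}}]
The Petersson norm of $\Theta(h, Z)$ is bounded uniformly in $h$ and $Z$.
\end{prop}

For a rational quadratic space, the additive lift of \cite[Theorem 14.3]{Borcherds} sends constant functions to holomorphic modular forms of singular weight. In that setting a non-zero form of singular weight is never cuspidal, because its Fourier coefficients are supported on isotropic vectors \cite{Resnikoff}. In the quaternionic setting the corresponding integral
$$\Phi(Z) := \int_{\Gamma_D(N) \backslash \SL_2(\IR)} \Theta(h, Z) \, \mathrm{d}h$$
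behaves differently.

\begin{thm}[{see Theorem \ref{thm:CuspForm}}]
The lift $\Phi$ is a holomorphic cusp form of singular weight, and it is non-zero for a suitable choice of $\Theta$.
\end{thm}

We restrict $\Phi$ to a family of points $Z(x, t)$, where $x$ lies in the hyperbolic space $\IH^n$ and $0 < \Im(t) < \pi$. The restriction solves the wave equation on a finite cover $M'$ of $M$, and a unit of a real quadratic field makes it periodic in $t$. It therefore has an expansion
$$\Phi(Z(x, t)) = \sum_{m \in \IZ} f_m(x) e^{i r_m t},$$
in which the $r_m$ form an arithmetic progression.

\begin{thm}[{see Theorem \ref{thm:Coefficients}}]
We have $\Delta f_m = (\kappa^2 + r_m^2) f_m$. Moreover, there is a constant $c > 0$ such that for $T \to \infty$
$$\sup_{x \in M'} \sum_{1 \leq m \leq T} \lvert f_m(x) \rvert^2 \ll T^{2\kappa} \quad \text{and} \quad \sum_{1 \leq m \leq T} \lVert f_m \rVert_2^2 \sim c\, T^{2 \kappa}.$$
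\end{thm}

So at every point the mean square of these functions is at most a constant times its average over $M'$. The local Weyl law, from which \eqref{eq:LocalBound} follows, makes the same statement for an orthonormal family of about $T^n$ eigenfunctions. Our family has only $T$ members, and this gives the main result.

\begin{thm}[{see Theorem \ref{thm:Main}}]
Let $M$ be an arithmetic hyperbolic manifold of the second type. Then a finite cover of $M$ has real $L^2$-normalized eigenfunctions $\psi_k$ with eigenvalues $\lambda_k \to \infty$, $\lambda_{k+1} / \lambda_k \to 1$, such that
$$\lVert \psi_k \rVert_\infty \ll \lambda_k^{1/4}.$$
\end{thm}

Interpolation then yields bounds which, for $n \geq 5$, save a power over those of \cite{Sogge} for every $p > 2$.

\begin{cor}[{see Corollary \ref{cor:Lp}}]
We have $\lVert \psi_k \rVert_p \ll \lambda_k^{\frac{1}{4} - \frac{1}{2p}}$ for $2 \leq p \leq \infty$, and $\lVert \psi_k \rVert_1 \gg \lambda_k^{-1/4}$.
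\end{cor}

All results are proved over an arbitrary totally real field. They concern a sparse sequence of eigenfunctions, and we obtain nothing for the rest of the spectrum or for even $n$.

\section{Skew-Hermitian Spaces}

Let $F$ be a totally real field of degree $d$. We write $F_\IR = F \otimes_\IQ \IR = \IR^d$, we denote the sum of the coordinates by $\tr$, and we indicate the component at the $j$-th real place by a superscript $(j)$. Let $D$ be a quaternion division algebra over $F$ which splits at all real places, and identify $D \otimes_\IQ \IR$ with $\operatorname{M}_2(F_\IR)$. The reduced norm becomes the determinant and the conjugation becomes $\overline{\alpha} = J \alpha^{\mathrm{t}} J^{-1}$, where $J = \left(\begin{smallmatrix} 0 & -1 \\ 1 & 0 \end{smallmatrix}\right)$. We write $\lvert \alpha \rvert$ for the Euclidean norm on $\operatorname{M}_2(F_\IR) = \IR^{4d}$. Fix a maximal order $\calO \subseteq D$ and put
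$$H := \SL_2(F_\IR), \qquad \Gamma_D(N) := \{ \alpha \in 1 + N \calO \mid \det \alpha = 1 \}.$$
As $D$ is a division algebra, $\Gamma_D(N) \backslash H$ is compact.

\begin{defn}
A \emph{skew-hermitian space} is a right $D$-module $V$ of finite rank with a non-degenerate biadditive form $B : V \times V \to D$ satisfying $B(w\alpha, w'\alpha') = \overline{\alpha} B(w, w') \alpha'$ and $B(w', w) = -\overline{B(w, w')}$.
\end{defn}

Every such space has an orthogonal basis, so that $V = \langle a_1 \rangle \oplus \ldots \oplus \langle a_r \rangle$ with $\overline{a_i} = -a_i \neq 0$. The matrices $J^{-1} a_i$ are symmetric. Let $E = F_\IR^{2r}$ be equipped with the $F_\IR$-valued bilinear form $(\cdot, \cdot)$ whose Gram matrix has the diagonal blocks $J^{-1} a_i$. We refer to the signature of $E^{(j)}$ as the signature of $V$ at the place $j$. An element of $V_\IR = V \otimes_\IQ \IR$ is a matrix $w = [p, q]$ with two columns $p, q \in E$, and
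\begin{align}\label{eq:Gram}
B([p, q], [p', q']) = J \begin{pmatrix} (p, p') & (p, q') \\ (q, p') & (q, q') \end{pmatrix}.
\end{align}
Taking traces gives the symplectic form
$$\langle [p, q], [p', q'] \rangle := \tr\big((p, q') - (q, p')\big),$$
which is rational on $V$. If $X \subseteq V$ is a $D$-subspace of rank $s$, then $X_\IR = U^2$ for a submodule $U \subseteq E$ which has dimension $2s$ at every place. By \eqref{eq:Gram} we have $X_\IR^\perp = (U^\perp)^2$, and $X$ is totally isotropic if and only if $U$ is.

The $\operatorname{M}_2(F_\IR)$-linear isometries of $V_\IR$ form the group $\prod_j O(E^{(j)})$. We denote its identity component by $G(V)$. By a lattice in $V$ we mean a $\IZ$-lattice of full rank, and a subgroup of $G(V)$ is called \emph{arithmetic} if it is commensurable with the stabilizer of a lattice.

\begin{defn}\label{defn:SecondType}
Let $n \geq 3$ be odd and let $V_1$ be a skew-hermitian space of signature $(1, n)$ at the first place and $(0, n+1)$ at the other places. A hyperbolic $n$-manifold is \emph{arithmetic of the second type} if, for some $F$, $D$ and $V_1$, its fundamental group is commensurable with the image of an arithmetic subgroup of $G(V_1)$ in $\SO^+(1, n)$.
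\end{defn}

The signs in this definition are no restriction, since $B$ can be multiplied by an element of $F^\times$. A space of signature $(1, n)$ contains no isotropic plane. Hence $V_1$ is anisotropic and the arithmetic subgroups of $G(V_1)$ are cocompact by \cite{BorelHC}.

\begin{lem}\label{lem:AuxiliaryLine}
For $V_1$ as in Definition \ref{defn:SecondType} there is a skew-hermitian space $V_2$ of rank one with the following properties.
\begin{enumerate}
\item[(i)] It has signature $(1, 1)$ at the first place and $(2, 0)$ at the other places.
\item[(ii)] The space $V_1 \oplus V_2$ is isotropic and has signature $(2, n+1)$ at every place.
\item[(iii)] Every arithmetic subgroup of $G(V_2)$ contains an element whose first component is non-trivial.
\end{enumerate}
\end{lem}

\begin{proof}
In a diagonalization of $V_1$ exactly one summand $\langle a \rangle$ is indefinite at the first place. Then $V_2 = \langle -a \rangle$ satisfies (i) and (ii). The element $a^2 = -\det a \in F$ is positive at the first place and negative at the others. By Dirichlet's theorem the unit groups of $F(a)$ and $F$ have ranks $d$ and $d - 1$, so $F(a)$ contains a unit of infinite order and relative norm one. Left multiplication by this unit is an isometry of $V_2$, and some power of it lies in the given arithmetic subgroup. Its first component is non-trivial, because the subgroup is discrete and the other factors of $G(V_2)$ are compact.
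\end{proof}

\section{Theta Distributions}

Let $V$ be a skew-hermitian space, let $\calS(E)$ be the Schwartz space of $E$ and put $e(z) = e^{2 \pi i z}$. For $w = [p, q] \in V_\IR$ we define
$$\rho(w) \varphi(x) := e\big(\tr (q, x + p/2)\big) \varphi(x + p).$$
These operators satisfy $\rho(w) \rho(w') = e(\langle w, w' \rangle / 2) \rho(w + w')$. Since every $E^{(j)}$ has even dimension, the Weil representation $\omega$ is a representation of $G(V) \times H$ on $\calS(E)$. We recall its standard properties, see \cite{Weil}, \cite{HoweTan}. For $g \in G(V)$, $h \in H$ and $a, b \in F_\IR$ with $a$ totally positive we have
\begin{gather*}
\omega(g) \varphi(x) = \varphi(g^{-1} x), \qquad \omega(g, h) \rho(w) \omega(g, h)^{-1} = \rho(g w h^{-1}), \\
\omega\begin{pmatrix} a & b/a \\ 0 & 1/a \end{pmatrix} \varphi(x) = \Big(\prod_j a^{(j)}\Big)^{r} e\big(\tr (b (x, x)) / 2\big) \varphi(ax),
\end{gather*}
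where $r$ is the rank of $V$. The complexified Lie algebra of the $j$-th factor of $H$ acts through the span of the operators
\begin{align}\label{eq:sl2}
Q = \sum_i \epsilon_i x_i^2, \qquad \Box = \sum_i \epsilon_i \partial_i^2, \qquad \calH = \sum_i \Big(x_i \partial_i + \frac{1}{2}\Big).
\end{align}
Here the $x_i$ are coordinates for an orthogonal basis of $E^{(j)}$ with norms $\epsilon_i = \pm 1$. Finally, let $E^{(j)} = E_+ \oplus E_-$ be an orthogonal decomposition into a positive and a negative definite space, with majorant $\lVert x \rVert^2 = (x_+, x_+) - (x_-, x_-)$. If $P_\pm$ are harmonic homogeneous polynomials on $E_\pm$, then $P_+ P_- e^{-\pi \lVert x \rVert^2}$ is an eigenvector of $\SO(2) \subseteq \SL_2(\IR)$ of weight
\begin{align}\label{eq:Weight}
\Big(\deg P_+ + \frac{\dim E_+}{2}\Big) - \Big(\deg P_- + \frac{\dim E_-}{2}\Big).
\end{align}

The space $E$ has no rational structure, so the usual sum over a lattice has to be replaced by the following notion.

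\begin{defn}
A \emph{theta distribution} for $V$ is a tempered distribution $\theta$ on $E$ for which there is a lattice $L \subseteq V$ with $\theta \circ \rho(\mu) = \theta$ for all $\mu \in L$. The space of theta distributions is denoted by $\calT(V)$.
\end{defn}

Choose a symplectic basis of $V$ over $\IQ$. By the Stone--von Neumann theorem there is an isomorphism $\calS(E) \simeq \calS(\IR^{2rd})$ which carries $\rho$ to the Schr\"odinger representation for this basis. In that model $\calT(V)$ is spanned by the sums over the sets $x + N \IZ^{2rd}$ with $x \in \IQ^{2rd}$ and $N \geq 1$. For $N \to \infty$ these sums converge to the evaluation at $x$. This shows

\begin{lem}\label{lem:Separation}
For every non-zero $\varphi \in \calS(E)$ there is a $\theta \in \calT(V)$ with $\theta(\varphi) \neq 0$.
\end{lem}

We need the transformation law of theta functions in the following form.

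\begin{thm}[{\cite{Weil}, \cite[Proposition 3.1.1]{GelbartRogawski}}]\label{thm:Congruence}
For every $\theta \in \calT(V)$ there is an $N \geq 1$ such that $\theta \circ \omega(\gamma) = \theta$ for all $\gamma \in \Gamma_D(N)$.
\end{thm}

\begin{proof}
We translate the adelic statements. The theta distributions are obtained from Weil's adelic theta functional by fixing a Schwartz function at the finite places. By \cite{Weil} this functional is invariant under the rational symplectic group, lifted canonically to the adelic metaplectic group. By \cite[Proposition 3.1.1]{GelbartRogawski} the metaplectic extension has a continuous splitting over the adelic points of a unitary group which agrees with this lift on rational points (see also \cite{Kudla}).

A summand $\langle a \rangle$ of $V$ is a plane over the quadratic extension $F(a)$, acting from the left, and $\langle u w, w' \rangle = \langle w, \overline{u} w' \rangle$ for $u \in F(a)$. Thus the norm one group of $D$ acts on each summand through a unitary group, and we obtain a splitting for it by taking the product over the summands. At the real places this splitting is $\omega$, because $H$ is perfect. The Schwartz function at the finite places is fixed by an open subgroup, and the assertion follows.
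\end{proof}

For $\varphi, \varphi' \in \calS(E)$ we define a Schwartz function on $V_\IR$ by
$$A_{\varphi, \varphi'}(w) := \int_E \rho(w) \varphi(x) \, \overline{\varphi'(x)} \, \mathrm{d}x$$
and we abbreviate $A_\varphi = A_{\varphi, \varphi}$. Note that $A_{\omega(g, h) \varphi}(w) = A_\varphi(g^{-1} w h)$. The next lemma is a variant of Janssen's representation from time-frequency analysis \cite{Janssen}.

\begin{lem}\label{lem:Square}
Let $\theta \in \calT(V)$. There are $\calO$-stable lattices $L \subseteq L' \subseteq V$ and a function $c : L' / 2L \to \IC$ such that
$$\lvert \theta(\varphi) \rvert^2 = \sum_{\mu \in L'} c(\mu) A_\varphi(\mu)$$
for all $\varphi \in \calS(E)$.
\end{lem}

\begin{proof}
Let $\theta$ be invariant under $L$. After shrinking $L$ we may assume that it is $\calO$-stable and contained in its symplectic dual $L'$. Then $L'$ is $\calO$-stable too, since $\langle w \alpha, w' \rangle = \langle w, w' \overline{\alpha} \rangle$.

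The function $A_{\varphi, \varphi'}$ arises from $\varphi \otimes \overline{\varphi'}$ by a linear change of variables and a partial Fourier transform. Hence there is a unique tempered distribution $C$ on $V_\IR$ with $\theta(\varphi) \overline{\theta(\varphi')} = C(A_{\varphi, \varphi'})$. Let $\nu \in L$. Replacing $\varphi$ by $\rho(\nu) \varphi$, or $\varphi'$ by $\rho(-\nu) \varphi'$, shows that $C$ is invariant under the two operators
$$A(w) \mapsto e(\pm \langle w, \nu \rangle / 2) A(w + \nu).$$
It is therefore invariant under multiplication by $e(\langle w, \nu \rangle)$ for all $\nu \in L$, which forces $C = \sum_{\mu \in L'} c(\mu) \delta_\mu$. The invariance now reads $c(\mu + \nu) = e(\langle \mu, \nu \rangle / 2) c(\mu)$, so $c$ is periodic modulo $2L$.
\end{proof}

\section{Orthogonal Modular Forms}

For the rest of the paper $V$ is an isotropic skew-hermitian space of signature $(2, l)$ at every place, with $l \geq 4$. We put $G = G(V)$ and $\kappa = \frac{l}{2} - 1$, which is a positive integer. The special unitary group of $V$ is absolutely almost simple over $F$, so the arithmetic subgroups of $G$ are irreducible lattices. Let $\calK$ be a connected component of the complex manifold
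$$\{ Z \in E \otimes_\IR \IC \mid (Z, Z) = 0 \text{ and } (Z, \overline{Z}) \text{ is totally positive} \}.$$
The group $G$ acts transitively on the set of $Z \in \calK$ with $(Z, \overline{Z}) = 2$.

\begin{defn}
Let $\Gamma \subseteq G$ be arithmetic. A holomorphic function $\Phi : \calK \to \IC$ is a \emph{modular form of singular weight} for $\Gamma$ if it is $\Gamma$-invariant and homogeneous of degree $-\kappa$ in each $Z^{(j)}$. It is a \emph{cusp form} if its \emph{Petersson norm}
$$\lvert \Phi(Z) \rvert \prod_j \big((Z, \overline{Z})^{(j)} / 2\big)^{\kappa / 2}$$
is bounded.
\end{defn}

The real and imaginary parts of $Z^{(j)}$ span a positive definite plane $E_+ \subseteq E^{(j)}$. In terms of the linear forms
$$\zeta = (x, Z), \qquad \eta = \frac{(x, \overline{Z})}{(Z, \overline{Z})}$$
the sum of the corresponding majorants is $\lVert x \rVert_Z^2 = \tr(4 \zeta \eta - (x, x))$. As in \cite{Oda}, \cite{RallisSchiffmann} and \cite{Borcherds} we use the Schwartz function
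$$\varphi_Z(x) := \prod_j \big(\eta^{(j)}\big)^\kappa \, e^{-\pi \lVert x \rVert_Z^2}.$$
It is homogeneous of degree $-\kappa$ in each $Z^{(j)}$ and satisfies $\varphi_{gZ} = \omega(g) \varphi_Z$. By \eqref{eq:Weight} its weight is $\kappa + 1 - \frac{l}{2} = 0$ at every place, so it is fixed by $\SO(2)^d \subseteq H$.

\section{Differential Operators}

In this section $I$ is a tempered distribution on $E$ which is invariant under $\omega(H)$. Then $I$ vanishes on the images of the operators \eqref{eq:sl2} and on all vectors of non-zero weight.

\begin{lem}\label{lem:Holomorphic}
The function $Z \mapsto I(\varphi_Z)$ is holomorphic on $\calK$.
\end{lem}

\begin{proof}
The map $Z \mapsto \varphi_Z$ is smooth with values in $\calS(E)$. We vary $Z$ at one place and omit the other factors of $\varphi_Z$ from the notation. Let $v$ be a tangent vector at $Z$, so that $(v, Z) = 0$, and let $\overline{\partial}$ be the antiholomorphic derivative in the direction $v$. Then $\overline{\partial} \zeta = 0$ and
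$$\overline{\partial} \eta = \frac{(x, \overline{v})}{(Z, \overline{Z})} - \frac{(x, \overline{Z}) (Z, \overline{v})}{(Z, \overline{Z})^2}.$$
This linear form vanishes at $x = Z$ and at $x = \overline{Z}$, so it depends only on $x_-$. By \eqref{eq:Weight} the function
$$f = \eta^{\kappa - 1} \, (\overline{\partial} \eta) \, e^{\pi Q - 4 \pi \zeta \eta}$$
has weight $\kappa - (1 + \frac{l}{2}) = -2$. Since $\frac{l + 2}{2} = \kappa + 2$, we have
$$\calH f = (2 \kappa + 2 + 2 \pi Q - 8 \pi \zeta \eta) f$$
and therefore
$$\overline{\partial} \varphi_Z = (\kappa - 4 \pi \zeta \eta) f = \frac{1}{2} \calH f - \pi Q f - f.$$
Each of the three terms is annihilated by $I$.
\end{proof}

Now let $E^{(1)} = W_1 \oplus W_2$ be an orthogonal decomposition, and let $Q_k, \Box_k, \calH_k$ be the operators \eqref{eq:sl2} formed with the coordinates of $W_k$. The Casimir operator of $O(W_k)$ acts on $\calS(E)$ by
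$$\calC_k = \sum_{i < i'} \epsilon_i \epsilon_{i'} (\epsilon_i x_i \partial_{i'} - \epsilon_{i'} x_{i'} \partial_i)^2.$$
Expanding the squares gives the classical identity
\begin{align}\label{eq:Casimir}
\calC_k - \kappa_k^2 = Q_k \Box_k - (\calH_k - 1)^2, \qquad \kappa_k := \frac{\dim W_k}{2} - 1.
\end{align}

\begin{lem}\label{lem:Casimir}
We have $I \circ (\calC_1 - \kappa_1^2) = I \circ (\calC_2 - \kappa_2^2)$.
\end{lem}

\begin{proof}
Invariance gives $I \circ Q_1 = - I \circ Q_2$, and likewise for $\Box$ and $\calH$. Operators with different indices commute, so
$$I \circ \big(Q_1 \Box_1 - (\calH_1 - 1)^2\big) = I \circ \big(\Box_2 Q_2 - (\calH_2 + 1)^2\big).$$
Now use $\Box_2 Q_2 = Q_2 \Box_2 + 4 \calH_2$ and \eqref{eq:Casimir}.
\end{proof}

\section{Siegel Theta Function}

\begin{defn}
For $\theta \in \calT(V)$ we define the \emph{Siegel theta function} on $H \times \calK$ by
$$\Theta(h, Z) := \theta(\omega(h) \varphi_Z).$$
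\end{defn}

By Theorem \ref{thm:Congruence} it is left invariant under some $\Gamma_D(N)$ in the variable $h$. For the other variable we have

\begin{lem}\label{lem:Invariance}
There is an arithmetic subgroup $\Gamma \subseteq G$ with $\Theta(h, \gamma Z) = \Theta(h, Z)$ for all $\gamma \in \Gamma$.
\end{lem}

\begin{proof}
We may assume $\theta \neq 0$. With the notation of Lemma \ref{lem:Square}, the elements of $G$ which preserve $L$ and $L'$ and act trivially on $L' / 2L$ form an arithmetic subgroup. For $\gamma$ in this group we have $\lvert \theta(\omega(\gamma) \varphi) \rvert = \lvert \theta(\varphi) \rvert$ for all $\varphi$. Hence $\theta \circ \omega(\gamma) = \chi(\gamma) \theta$ for a character $\chi$. The simple factors of $G$ have real rank two, so lattices in $G$ have finite abelianization by \cite{Kazhdan}. Thus we can take $\Gamma = \ker \chi$.
\end{proof}

The following lemma shows that the leading term of $\Theta$ at a cusp vanishes.

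\begin{lem}\label{lem:Vanishing}
Let $X \subseteq V$ be an isotropic $D$-line and $Z \in \calK$. Then
$$\int_{X_\IR} A_{\varphi_Z}(w + w') \, \mathrm{d}w' = 0 \qquad \text{for all } w \in X_\IR^\perp.$$
\end{lem}

\begin{proof}
Write $X_\IR = U^2$ and $\varphi' = \rho(-w) \varphi_Z$. As $w$ is orthogonal to $X_\IR$ and $U$ is isotropic, we have for $p, q \in U$
$$A_{\varphi_Z}(w + [p, q]) = \int_E e(\tr(q, x)) \varphi_Z(x + p) \overline{\varphi'(x)} \, \mathrm{d}x.$$
By Fourier inversion, integration over $q \in U$ restricts $x$ to $U^\perp$. It is therefore enough to prove $\int_U \varphi_Z(x + p) \, \mathrm{d}p = 0$ for $x \in U^\perp$.

This integral is a product over the places, and we consider one factor. After translating $x$ by an element of $U$, we may assume that it is orthogonal to $U$ for the majorant as well. Then $x_+$ is orthogonal to the projection of $U$ to $E_+$. This projection is bijective, because $U$ is an isotropic plane and $E_-$ is definite. Hence $x_+ = 0$ and
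$$\varphi_Z(x + p) = e^{-\pi \lVert x \rVert_Z^2} \, \eta(p)^\kappa e^{-4 \pi (Z, \overline{Z}) \lvert \eta(p) \rvert^2}.$$
The map $\eta : U \to \IC$ is an isomorphism of real vector spaces. Since $\kappa > 0$, the integral vanishes by rotation.
\end{proof}

\begin{prop}\label{prop:ThetaBounded}
The function $\Theta(h, Z)$ is bounded on the set of $(h, Z) \in H \times \calK$ with $(Z, \overline{Z}) = 2$.
\end{prop}

\begin{proof}
Since $\Gamma_D(N) \backslash H$ is compact, we may restrict $h$ to a compact set. No implied constant below depends on $h$ or $Z$. Equip $V_\IR$ with the Euclidean norm $\lVert [p, q] \rVert^2 = \lVert p \rVert_Z^2 + \lVert q \rVert_Z^2$. Then
$$\lvert B(w, w') \rvert \leq \lVert w \rVert \, \lVert w' \rVert \quad \text{and} \quad \lVert w \alpha \rVert \leq \lVert w \rVert \, \lvert \alpha \rvert.$$
By Lemma \ref{lem:Square} we have
\begin{align}\label{eq:ThetaSquare}
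\lvert \Theta(h, Z) \rvert^2 = \sum_{\mu \in L'} c(\mu) A(\mu), \qquad A(w) := A_{\varphi_Z}(w h).
\end{align}
The points $Z$ under consideration form one $G$-orbit. Hence the Schwartz seminorms of $A$, taken with respect to $\lVert \cdot \rVert$, are $O(1)$.

The values of $B$ on $L'$ lie in a lattice of $D$. So there is an $\varepsilon_0 > 0$ such that each non-zero value has norm at least $\varepsilon_0^2$. Let $\mu_0$ be a shortest non-zero vector of $L'$ and put $\varepsilon = \lVert \mu_0 \rVert$. If $\varepsilon \geq \varepsilon_0$, then the points of $L'$ are uniformly separated and \eqref{eq:ThetaSquare} is $O(1)$.

Assume now that $\varepsilon < \varepsilon_0$. Then $B(\mu_0, \mu_0) = 0$, so $X = \mu_0 D$ is an isotropic line. Let $\delta(\mu)$ be the distance from $\mu \in L'$ to $X_\IR$. We claim that
\begin{align}\label{eq:Distance}
\delta(\mu) \geq \varepsilon_0^2 / \varepsilon \quad \text{if } \mu \notin X^\perp, \qquad \delta(\mu) \geq \varepsilon_0 \quad \text{if } \mu \notin X.
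\end{align}
To see this, let $w \in X_\IR$. If $\mu \notin X^\perp$, then
$$\varepsilon_0^2 \leq \lvert B(\mu_0, \mu) \rvert = \lvert B(\mu_0, \mu + w) \rvert \leq \varepsilon \lVert \mu + w \rVert,$$
which gives both inequalities. If $\mu \in X^\perp \setminus X$, then $B(\mu, \mu) \neq 0$, since $E^{(1)}$ has no isotropic subspace of dimension four. In this case
$$\varepsilon_0^2 \leq \lvert B(\mu, \mu) \rvert = \lvert B(\mu + w, \mu + w) \rvert \leq \lVert \mu + w \rVert^2,$$
and the claim follows.

Consider the lattice $\Lambda = 2L \cap X$ in $X_\IR$ and put $N_0 = [L' : 2L]$. The non-zero vectors of $\Lambda$ have length at least $\varepsilon$, so $\vol(X_\IR / \Lambda) \gg \varepsilon^{4d}$. On the other hand $\Lambda$ contains $N_0 \mu_0 \calO$, so $X_\IR$ is spanned by vectors of $\Lambda$ of length $O(\varepsilon)$. Hence the non-zero vectors of the Euclidean dual lattice $\Lambda^* \subseteq X_\IR$ have length $\gg \varepsilon^{-1}$. The function $c$ is constant on the cosets of $\Lambda$, and Poisson summation yields
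$$\lvert \Theta(h, Z) \rvert^2 \ll \varepsilon^{-4d} \sum_{\mu \in L' / \Lambda} \sum_{\nu \in \Lambda^*} \left\lvert \int_{X_\IR} A(\mu + w) e(-\nu \cdot w) \, \mathrm{d}w \right\rvert.$$
For every $k$ the integral is $O_k\big((1 + \delta(\mu) + \lVert \nu \rVert)^{-k}\big)$. It vanishes for $\nu = 0$ and $\mu \in X^\perp$ by Lemma \ref{lem:Vanishing}, because $X_\IR$ and $X_\IR^\perp$ are stable under $h$. In all other terms we have $\delta(\mu) + \lVert \nu \rVert \gg \varepsilon^{-1}$. Thus
$$\lvert \Theta(h, Z) \rvert^2 \ll_k \sum_{\mu \in L' / \Lambda} \sum_{\nu \in \Lambda^*} (1 + \delta(\mu) + \lVert \nu \rVert)^{4d - k}.$$
By \eqref{eq:Distance} the image of $L'$ in $V_\IR / X_\IR$ is uniformly separated, and each of its points comes from at most $N_0$ classes in $L' / \Lambda$. The lattice $\Lambda^*$ is uniformly separated as well. So the last sum is $O(1)$ for large $k$.
\end{proof}

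\begin{rem}
The proof uses that $D$ is a division algebra. For $D = \operatorname{M}_2(F)$ the quotient of $H$ is not compact, and $\mu_0 D$ may belong to an isotropic line of $E$ instead of an isotropic plane. The analogue of Lemma \ref{lem:Vanishing} fails for lines when $\kappa$ is even.
\end{rem}

\section{Lifting the Constant Function}

Let $\theta \in \calT(V)$ be fixed by $\Gamma_D(N)$. Then
$$I(\varphi) := \int_{\Gamma_D(N) \backslash H} \theta(\omega(h) \varphi) \, \mathrm{d}h$$
is an $H$-invariant tempered distribution. We define the \emph{theta lift}
$$\Phi(Z) := I(\varphi_Z) = \int_{\Gamma_D(N) \backslash H} \Theta(h, Z) \, \mathrm{d}h.$$

\begin{thm}\label{thm:CuspForm}
The theta lift $\Phi$ is a cusp form of singular weight for an arithmetic subgroup $\Gamma \subseteq G$. It is non-zero for a suitable choice of $\theta$ and of the component $\calK$.
\end{thm}

\begin{proof}
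The first assertion follows from Lemma \ref{lem:Holomorphic}, Lemma \ref{lem:Invariance} and Proposition \ref{prop:ThetaBounded}. For the second one we will calculate a Fourier--Jacobi coefficient.

Since $V$ is isotropic, we can write $V = X \oplus V_0 \oplus \xi D$, where $X$ and $\xi D$ are isotropic lines and $V_0$ is the orthogonal complement of their sum. The quadratic space $E_0$ attached to $V_0$ is negative definite of dimension $2 \kappa$ at every place. We write $\rho_0$ and $\omega_0$ for the representations on $\calS(E_0)$. Let $\xi = [p_0, q_0]$ and $X_\IR = U^2$, and let $u_1, u_2$ be the $F_\IR$-basis of $U$ which is dual to $p_0, q_0$. Define
$$R : \calS(E) \to \calS(E_0), \qquad R \varphi(y) = \int_{F_\IR^2} \varphi(x_1 u_1 + x_2 u_2 + y) \, \mathrm{d}x_1 \mathrm{d}x_2.$$
This map intertwines the operators $Q$ and $\Box$ of $E$ with those of $E_0$. They generate the complexified Lie algebra of $H$, so $R \omega(h) = \omega_0(h) R$. For $\alpha \in \operatorname{M}_2(F_\IR)$ put $\varphi^\sharp(\alpha) = R \rho(\xi \alpha) \varphi$. Explicitly, $\varphi^\sharp(\alpha)(y)$ equals
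\begin{align}\label{eq:PartialFourier}
\int_{F_\IR^2} e\big(\tr(\alpha_{12} x_1 + \alpha_{22} x_2)\big) \varphi(x_1 u_1 + x_2 u_2 + y + \alpha_{11} p_0 + \alpha_{21} q_0) \, \mathrm{d}x_1 \mathrm{d}x_2,
\end{align}
which is a Schwartz function of $(\alpha, y)$. For $s \in F_\IR$ let $g_s \in G$ be given by
$$g_s x = x + s (x, u_1) u_2 - s (x, u_2) u_1.$$
The commutation relations and \eqref{eq:PartialFourier} give, for $w \in X_\IR$ and $w_0 \in V_{0, \IR}$,
\begin{align*}
(\rho(w) \varphi)^\sharp(\alpha) &= e(\langle \xi \alpha, w \rangle) \varphi^\sharp(\alpha), & (\omega(h) \varphi)^\sharp(\alpha) &= \omega_0(h) \varphi^\sharp(\alpha h), \\
(\rho(w_0) \varphi)^\sharp(\alpha) &= \rho_0(w_0) \varphi^\sharp(\alpha), & (\omega(g_s) \varphi)^\sharp(\alpha) &= e(\tr(s \det \alpha)) \varphi^\sharp(\alpha), \\
(\rho(\xi \alpha') \varphi)^\sharp(\alpha) &= \varphi^\sharp(\alpha + \alpha'). &&
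\end{align*}

Take $\theta_0 \in \calT(V_0)$ and, using Theorem \ref{thm:Congruence}, an $N$ such that $\Gamma_D(N)$ fixes $\theta_0$. We set
$$\theta(\varphi) := \sum_{\alpha \in 1 + N \calO} \theta_0(\varphi^\sharp(\alpha)).$$
By the three formulas on the left $\theta$ is a theta distribution for $V$, and by the first formula on the right it is fixed by $\Gamma_D(N)$. Let
$$Z_0 = \frac{1}{\sqrt{2}} \big((u_1 + p_0) + i (u_2 + q_0)\big)$$
and let $\calK$ be the component containing $Z_0$. Then
$$\Phi(g_s Z_0) = \int_{\Gamma_D(N) \backslash H} \sum_{\alpha \in 1 + N \calO} e(\tr(s \det \alpha)) \, \theta_0\big(\omega_0(h) \varphi_{Z_0}^\sharp(\alpha h)\big) \, \mathrm{d}h.$$
This is an absolutely convergent Fourier series in $s$. The $\alpha$ with $\det \alpha = 1$ are exactly the elements of $\Gamma_D(N)$. So the coefficient of $e(\tr s)$ unfolds to $\theta_0(\varphi^*)$, where
$$\varphi^* := \int_H \omega_0(h) \varphi_{Z_0}^\sharp(h) \, \mathrm{d}h.$$
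Observe that $\varphi^*$ depends neither on $\theta_0$ nor on $N$. By Lemma \ref{lem:Separation} it remains to show that it is a non-zero Schwartz function.

It is a tensor product over the places, and we consider one factor. For $x = x_1 u_1 + x_2 u_2 + y + y_1 p_0 + y_2 q_0$ we have
$$\varphi_{Z_0}(x) = 2^{-3\kappa/2} \big(x_1 + y_1 - i (x_2 + y_2)\big)^\kappa e^{-\pi (x_1^2 + x_2^2 + y_1^2 + y_2^2)} \varphi_0(y)$$
with $\varphi_0(y) = e^{\pi (y, y)}$. The polynomial is harmonic in $(x_1, x_2)$, so \eqref{eq:PartialFourier} becomes
$$\varphi_{Z_0}^\sharp(\alpha) = 2^{-3\kappa/2} P(\alpha)^\kappa e^{-\pi \lvert \alpha \rvert^2} \varphi_0, \qquad P(\alpha) = \alpha_{11} + \alpha_{22} + i (\alpha_{12} - \alpha_{21}).$$
The seminorms of $\omega_0(h) \varphi_0$ grow polynomially in $\lvert h \rvert$, so the integral defining $\varphi^*$ converges in $\calS(E_0)$. For $h = \left(\begin{smallmatrix} a & b/a \\ 0 & 1/a \end{smallmatrix}\right)$ with $a > 0$ we have
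$$\int_{E_0} \omega_0(h) \varphi_0(y) \, \varphi_0(y) \, \mathrm{d}y = \frac{a^\kappa}{(1 + a^2 + ib)^\kappa} = P(h)^{-\kappa},$$
and therefore
$$\int_{E_0} \big(\omega_0(h) \varphi_{Z_0}^\sharp(h)\big)(y) \, \varphi_0(y) \, \mathrm{d}y = 2^{-3\kappa/2} e^{-\pi \lvert h \rvert^2}.$$
Both sides are right invariant under $\SO(2)$, since $\omega_0(h) \varphi_{Z_0}^\sharp(h) = (\omega(h) \varphi_{Z_0})^\sharp(1)$ and $\varphi_{Z_0}$ has weight zero. Hence the identity holds for all $h$. Integrating it over $h$ gives $\int_{E_0} \varphi^* \varphi_0 \, \mathrm{d}y > 0$, so $\varphi^* \neq 0$.
\end{proof}

\begin{rem}
The calculation exhibits $\Phi$ as a quaternionic analogue of the lift of \cite{Gritsenko}, applied to a Jacobi form of singular weight. The use of theta lifts from a small anisotropic group to produce non-tempered cusp forms goes back to \cite{HowePS}. Quaternionic dual pairs were applied to the cohomology of arithmetic quotients in \cite{Li}.
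\end{rem}

\section{Hyperbolic Fourier Coefficients}

Let $M$ be an arithmetic hyperbolic $n$-manifold of the second type, defined by $V_1$. We take $V = V_1 \oplus V_2$ with $V_2$ as in Lemma \ref{lem:AuxiliaryLine}, so that $l = n + 1$ and $\kappa = \frac{n-1}{2}$, and we write $E = E_1 \oplus E_2$ accordingly. Fix a non-zero theta lift $\Phi(Z) = I(\varphi_Z)$ and a group $\Gamma$ as in Theorem \ref{thm:CuspForm}.

We realize $\IH^n$ as one sheet of the hyperboloid $(x, x) = 1$ in $E_1^{(1)}$. Choose a torsion-free subgroup $\Gamma_1 \subseteq \Gamma \cap G(V_1)$ of finite index whose image lies in the fundamental group of $M$. Then
$$M' := \Gamma_1 \backslash \IH^n$$
is a finite cover of $M$. From now on all invariant measures of finite volume are normalized to have mass one.

Let $v_+, v_-$ be an orthogonal basis of $E_2^{(1)}$ with $(v_\pm, v_\pm) = \pm 1$. For $x \in \IH^n$ and $t = s + iy$ with $0 < y < \pi$ define
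$$Z(x, t) := \big(x + \sinh(t) v_+ + \cosh(t) v_-, Z^{(2)}, \ldots, Z^{(d)}\big),$$
where the real and imaginary parts of $Z^{(j)}$ form a fixed orthonormal basis of $E_2^{(j)}$. This vector is isotropic, and its product with its conjugate equals $2 \sin^2 y$ at the first place and $2$ at the other places. The first component of $Z(x, i \pi / 2)$ is $x + i v_+$. So we can choose the sign of $v_+$ and the orientations of the $Z^{(j)}$ in such a way that $Z(x, t) \in \calK$ for all $x$ and $t$. We put
$$u(x, t) := \Phi(Z(x, t)).$$

\begin{prop}\label{prop:Wave}
The function $u$ is smooth, $\Gamma_1$-invariant in $x$ and holomorphic in $t$. It has the following properties.
\begin{enumerate}
\item[(i)] We have $u(x, s + iy) \ll (\sin y)^{-\kappa}$ uniformly in $x$, $s$ and $y$.
\item[(ii)] There are $\ell > 0$ and $\vartheta \in [0, 2\pi)$ with $u(x, t + \ell) = e^{i \vartheta} u(x, t)$.
\item[(iii)] We have $(\Delta - \kappa^2) u = - \partial_t^2 u$.
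\end{enumerate}
\end{prop}

\begin{proof}
The first assertions follow from the holomorphy and the invariance of $\Phi$, since $\Gamma_1$ acts trivially on $E_2$. Property (i) says that the Petersson norm of $\Phi$ is bounded.

By Lemma \ref{lem:AuxiliaryLine} there is a $\gamma_2 \in \Gamma \cap G(V_2)$ with non-trivial first component. This component translates $t$ by a real number $\ell \neq 0$, and after inverting $\gamma_2$ if necessary we have $\ell > 0$. The other components rotate the planes $E_2^{(j)}$, so they multiply the $Z^{(j)}$ by numbers of absolute value one. Now (ii) follows from the homogeneity of $\Phi$.

For (iii) we apply Lemma \ref{lem:Casimir} with $W_k = E_k^{(1)}$, so that $\kappa_1 = \kappa$ and $\kappa_2 = 0$. Form $\calC_1$ with a basis containing $x$. It is the sum of the squares of the generators of rotations about $x$, minus the sum of the squares of the generators of $n$ boosts. The rotations fix $Z(x, t)$, and the boosts move $x$ along orthogonal geodesics of unit speed. From $\omega(g) \varphi_Z = \varphi_{gZ}$ we obtain $I(\calC_1 \varphi_{Z(x, t)}) = \Delta u(x, t)$. In the same way $I(\calC_2 \varphi_{Z(x, t)}) = - \partial_t^2 u(x, t)$.
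\end{proof}

\begin{defn}
Let $r_m = (2 \pi m + \vartheta) / \ell$. The \emph{hyperbolic Fourier coefficients} of $\Phi$ are the smooth functions $f_m$ on $M'$ determined by
$$u(x, t) = \sum_{m \in \IZ} f_m(x) e^{i r_m t}.$$
\end{defn}

To bound them from below we need an equidistribution statement. Put $S = G(V_1) \times G(V_2)$ and $\Gamma_S = \Gamma_1 \times \gamma_2^{\IZ}$, with $\gamma_2$ as in the last proof. Then $\Gamma_S$ is a cocompact lattice in $S$ and is contained in $\Gamma$. Fix $x_0 \in \IH^n$. Let $b_\beta \in G$ be the boost in the plane spanned by $x_0$ and $v_-$ which sends $x_0$ to $\cosh(\beta) x_0 + \sinh(\beta) v_-$. Apart from the passage to an identity component, the next lemma is a special case of \cite[Theorem 1.2]{EskinMcMullen}. We reproduce the argument given there.

\begin{lem}\label{lem:Equidistribution}
For every bounded continuous function $f$ on $\Gamma \backslash G$ we have
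$$\lim_{\beta \to \infty} \int_{\Gamma_S \backslash S} f(g b_\beta) \, \mathrm{d}g = \int_{\Gamma \backslash G} f(g) \, \mathrm{d}g.$$
\end{lem}

\begin{proof}
All measures involved are probability measures, so we may assume that $f$ has compact support. Write $b_\beta = \exp(\beta Y_0)$ and decompose the Lie algebra of $G$ into the eigenspaces $\mathfrak{g}_{-1}, \mathfrak{g}_0, \mathfrak{g}_1$ of $\operatorname{ad} Y_0$. Let $\sigma$ be the conjugation by the map which is $1$ on $E_1$ and $-1$ on $E_2$. Its fixed space is the Lie algebra $\mathfrak{s}$ of $S$. Since $\sigma Y_0 = -Y_0$, it interchanges $\mathfrak{g}_{-1}$ and $\mathfrak{g}_1$. Writing $Y = (Y + \sigma Y) - \sigma Y$ for $Y \in \mathfrak{g}_{-1}$, we see that $\mathfrak{s}$ has a complement $\mathfrak{q} \subseteq \mathfrak{g}_0 \oplus \mathfrak{g}_1$.

Let $Y$ range over a small ball around $0$ in $\mathfrak{q}$. The map $(g, Y) \mapsto g \exp(Y)$ is a local diffeomorphism, so the normalized product measure has an absolutely continuous image on $\Gamma \backslash G$. As $\Gamma$ is irreducible, the flow $b_\beta$ is mixing by \cite{HoweMoore}. Hence the average of $f(g \exp(Y) b_\beta)$ over $g$ and $Y$ tends to the integral of $f$. On the other hand
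$$g \exp(Y) b_\beta = g b_\beta \exp(e^{-\beta \operatorname{ad} Y_0} Y),$$
and $e^{-\beta \operatorname{ad} Y_0}$ is bounded on $\mathfrak{q}$ for $\beta \geq 0$. Since $f$ is uniformly continuous, the assertion follows by shrinking the ball.
\end{proof}

The two estimates in the next theorem correspond to the classical results of Hecke and Rankin on the coefficients of elliptic cusp forms.

\begin{thm}\label{thm:Coefficients}
The hyperbolic Fourier coefficients have the following properties.
\begin{enumerate}
\item[(i)] We have $\Delta f_m = (\kappa^2 + r_m^2) f_m$.
\item[(ii)] We have $\sum_{1 \leq m \leq T} \lvert f_m(x) \rvert^2 \ll T^{2 \kappa}$ uniformly in $x \in M'$ and $T \geq 1$.
\item[(iii)] There is a $c > 0$ with $\sum_{1 \leq m \leq T} \lVert f_m \rVert_2^2 \sim c\, T^{2 \kappa}$ for $T \to \infty$.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (i) follows by comparing coefficients in Proposition \ref{prop:Wave} (iii). By Parseval's identity we have
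\begin{align}\label{eq:Parseval}
\sum_{m \in \IZ} \lvert f_m(x) \rvert^2 e^{-2 r_m y} = \frac{1}{\ell} \int_0^\ell \lvert u(x, s + iy) \rvert^2 \, \mathrm{d}s.
\end{align}
For $y = 1/T$ the right hand side is $O(T^{2\kappa})$ by Proposition \ref{prop:Wave} (i), and $e^{-2 r_m y} \gg 1$ for $1 \leq m \leq T$. This proves (ii).

For (iii) put $Z_1 = Z(x_0, i \pi / 2)$ and $f(g) = \lvert \Phi(g Z_1) \rvert^2$. By Theorem \ref{thm:CuspForm} this is a bounded continuous function on $\Gamma \backslash G$ whose integral $c_0$ is positive. For $0 < y < \pi / 2$ define $\beta > 0$ by $\cosh \beta = 1 / \sin y$. The first component of $b_\beta Z_1$ is
$$\frac{x_0 + i \sin(y) v_+ + \cos(y) v_-}{\sin y},$$
that is, the first component of $Z(x_0, iy)$ divided by $\sin y$. If $g \in S$ sends $x_0$ to $x$ and translates $t$ by $s$, we obtain
$$f(g b_\beta) = (\sin y)^{2 \kappa} \lvert u(x, s + iy) \rvert^2.$$
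The invariant measure of $\Gamma_S \backslash S$ projects to the product measure on $M' \times \IR / \ell \IZ$. So integrating \eqref{eq:Parseval} over $M'$ and applying Lemma \ref{lem:Equidistribution} yields
$$\sum_{m \in \IZ} \lVert f_m \rVert_2^2 \, e^{-2 r_m y} \sim c_0 \, y^{-2 \kappa} \qquad \text{for } y \to 0.$$
The terms with $m < 0$ increase with $y$, so their sum is at most its value at $y = \pi / 2$. Hence the same asymptotic formula holds for the sum over $m \geq 1$. Its coefficients are non-negative, and (iii) follows from Karamata's Tauberian theorem \cite[Chapter I]{Korevaar}.
\end{proof}

\begin{thm}\label{thm:Main}
There are real eigenfunctions $\psi_k$ of $\Delta$ on $M'$ with $\lVert \psi_k \rVert_2 = 1$, whose eigenvalues satisfy $\lambda_k \to \infty$ and $\lambda_{k+1} / \lambda_k \to 1$, such that
$$\lVert \psi_k \rVert_\infty \ll \lambda_k^{1/4}.$$
\end{thm}

\begin{proof}
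Let $c$ be the constant of Theorem \ref{thm:Coefficients} (iii) and call $m \geq 1$ \emph{good} if
$$\lVert f_m \rVert_2^2 \geq c \kappa \, m^{2 \kappa - 1}.$$
Fix $\delta > 0$. If the interval $(T, (1 + \delta) T]$ contains no good integer, then
$$\sum_{T < m \leq (1 + \delta) T} \lVert f_m \rVert_2^2 \leq \Big(\frac{c}{2} + o(1)\Big) \big((1 + \delta)^{2 \kappa} - 1\big) T^{2 \kappa}.$$
For large $T$ this contradicts Theorem \ref{thm:Coefficients} (iii). Hence the good integers form an infinite increasing sequence $m_k$ with $m_{k+1} / m_k \to 1$.

Theorem \ref{thm:Coefficients} (ii) with $T = m$ gives $\lVert f_m \rVert_\infty \ll m^\kappa$. For good $m$ it follows that
$$\lVert f_m \rVert_\infty \ll m^{1/2} \lVert f_m \rVert_2.$$
Either the real or the imaginary part of $f_{m_k}$ has $L^2$-norm at least $\lVert f_{m_k} \rVert_2 / \sqrt{2}$. Let $\psi_k$ be this part, divided by its norm. It is an eigenfunction with eigenvalue $\lambda_k = \kappa^2 + r_{m_k}^2 \sim (2 \pi m_k / \ell)^2$, and $\lVert \psi_k \rVert_\infty \ll m_k^{1/2} \ll \lambda_k^{1/4}$.
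\end{proof}

\begin{rem}
The spectral parameters $r_{m_k}$ lie in an arithmetic progression determined by a unit, like those of the wave forms which Maass attached to real quadratic fields \cite{Maass}. In representation theoretic terms, the passage from $\Phi$ to the $f_m$ is the restriction of a minimal representation of $O(2, n+1)$ to $O(1, n) \times O(1, 1)$. The local theory of such restrictions and its relation to the wave equation are developed in \cite{KobayashiOrsted}.
\end{rem}

\begin{cor}\label{cor:Lp}
For $2 \leq p \leq \infty$ we have $\lVert \psi_k \rVert_p \ll \lambda_k^{\frac{1}{4} - \frac{1}{2p}}$. Moreover $\lVert \psi_k \rVert_1 \gg \lambda_k^{-1/4}$.
\end{cor}

\begin{proof}
Since $\lVert \psi_k \rVert_2 = 1$, H\"older's inequality gives $\lVert \psi_k \rVert_p \leq \lVert \psi_k \rVert_\infty^{1 - 2/p}$ and $1 \leq \lVert \psi_k \rVert_1 \lVert \psi_k \rVert_\infty$. Now apply Theorem \ref{thm:Main}.
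\end{proof}

\end{document}
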